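\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Components without motivic points]{Components of the Betti moduli space without points of geometric origin}
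\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Simpson, every local system on a smooth complex projective variety can be deformed to a complex variation of Hodge structure. We show that it cannot always be deformed to a local system of geometric origin, or even to a direct factor of an integral variation. This happens already in rank two, on a surface defined over a number field. The failure can be forced by the fundamental group alone: we construct a projective group and a component of its character variety which contains no point of geometric origin on any smooth projective variety with that fundamental group. We also find a component without arithmetic points, and tame local systems of geometric origin on $\PP^1\setminus\{0,1,\infty\}$ in characteristic $p$ whose lifts are not of geometric origin.
\end{abstract}

\maketitle

\section{Introduction}

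Let $X$ be a smooth connected complex quasi-projective variety. We write $M_B(X,r)$ for the complex affine variety of semi-simple local systems of rank $r$ on $X$, and $M_B(\Gamma,r)$ for its analogue for a finitely presented group $\Gamma$. A semi-simple local system is {\it of geometric origin} if, on some dense Zariski open subset of $X$, it is a direct factor of a sum of local systems $R^ig_*\C$ with $g$ smooth and projective. We call it {\it $\Z$-Hodge} if, on some dense Zariski open subset, it is a direct factor of a sum of complexified polarizable variations of $\Z$-Hodge structure. The first property implies the second.

\begin{thm}[A component without motivic points]\label{thm:two}
There are a smooth projective surface $X$ defined over a number field and a two-dimensional connected component $M$ of $M_B(X,2)$ such that
\begin{itemize}
\item[1)] all points of $M$ are irreducible local systems;
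\item[2)] no point of $M$ is $\Z$-Hodge.
\end{itemize}
In particular, no local system in $M$ can be deformed to one of geometric origin.
\end{thm}

Since $M_B(X,r)$ depends only on $\pi_1(X)$, one might hope to recover a point of geometric origin by changing $X$ while keeping its fundamental group. This fails as well.

\begin{thm}[Topological obstruction]\label{thm:group}
There are a finitely presented group $\Gamma$, an integer $r$ and a two-dimensional connected component $M$ of $M_B(\Gamma,r)$ such that
\begin{itemize}
\item[1)] $\Gamma$ is the fundamental group of a smooth projective surface defined over a number field;
\item[2)] for every smooth complex projective variety $X$ and every isomorphism $\pi_1(X)\cong\Gamma$, no point of $M$ is $\Z$-Hodge on $X$.
\end{itemize}
\end{thm}

The group $\Gamma$ is a split extension of a hyperbolic triangle group by a finite group.

\medskip

We recall the background. For $X$ projective, Simpson proved that every connected component of $M_B(X,r)$ contains a polarizable complex variation of Hodge structure \cite[Theorem~3]{Sim92}, and conjectured that isolated points are of geometric origin \cite[p.~9]{Sim92}. Budur--Wang \cite{BW20} and Esnault--Kerz \cite[Conjecture~1.1]{EK23} conjectured that the points of geometric origin are Zariski dense. Landesman--Litt disproved density on very general curves \cite[Corollary~1.2.10]{LL24a}, and also for arithmetic local systems on generic curves \cite[Theorem~8.1.2]{LL24b}. The work closest to ours is that of Lam \cite{Lam22}. He proved finiteness theorems for rank two local systems of geometric origin on curves of genus two and, for unipotent local monodromy, on four-punctured lines. These give further counterexamples to density.

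In those examples the moduli space of semi-simple local systems is connected and contains the trivial local system. They therefore leave open the weakest consequence of the density conjectures, which is the motivic analogue of Simpson's theorem: {\it does every connected component contain at least one point of geometric origin?} Theorems~\ref{thm:two} and~\ref{thm:group} answer this question.

\medskip

Both theorems come from one explicit cubic surface. Put
\[ (p_1,p_2,p_3,p_4)=(13,17,19,23),\qquad n=p_1p_2p_3p_4.\]
Let $\zeta=(\zeta_1,\dots,\zeta_4)$, where $\zeta_j$ is a root of unity of order $p_j$. All choices of $\zeta$ are Galois conjugate. Put
\[ \xi_1=\zeta_1\zeta_2,\quad \xi_2=\zeta_1\zeta_2^{-1},\quad \xi_3=\zeta_3\zeta_4,\quad \xi_4=\zeta_3\zeta_4^{-1},\qquad a_j=\xi_j+\xi_j^{-1}.\]
For $\lambda\in\C\setminus\{0,1\}$ let $U_\lambda=\PP^1\setminus\{0,\lambda,1,\infty\}$. Let $M_\lambda=M_\lambda(\zeta)$ be the variety of $\SL_2(\C)$-local systems on $U_\lambda$ whose local monodromies at $0,\lambda,1,\infty$ have traces $a_1,a_2,a_3,a_4$.

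A complex local system is {\it arithmetic} if, under some isomorphism $\C\cong\bar\Q_\ell$, it comes from an $\ell$-adic local system on a model of the variety over a finitely generated field.

\begin{thm}\label{thm:line}
\begin{itemize}
\item[1)] There is $\lambda_0>0$ such that for $0<|\lambda|<\lambda_0$ no point of $M_\lambda$ is $\Z$-Hodge.
\item[2)] If $\lambda$ is transcendental, no point of $M_\lambda$ is arithmetic.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:arith}
There are a smooth complex projective surface $X$ and a connected component of $M_B(X,2)$ which contains neither an arithmetic nor a $\Z$-Hodge point.
\end{cor}

In characteristic $p$ the same local monodromies do occur on local systems of geometric origin. By the {\it lift} of a tame local system we mean its pull-back under the specialization homomorphism of fundamental groups.

\begin{cor}\label{cor:lift}
There is an integer $r$ with the following property. For all sufficiently large primes $p$ and all primes $\ell\ne p$, there is a tame semi-simple $\ell$-adic local system of rank $r$ and of geometric origin on $\PP^1\setminus\{0,1,\infty\}$ over $\bar\F_p$ whose lift to $\C$ is not $\Z$-Hodge.
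\end{cor}

We describe the proof of Theorem~\ref{thm:line} 1). Let $x$ be the trace of the monodromy of a $\Z$-Hodge point along the circle which separates $0,\lambda$ from $1,\infty$. For small $\lambda$ this circle is short in the hyperbolic metric, so all conjugates of $x$ are close to $[-2,2]$. This use of the Schwarz lemma goes back to Borel's proof of the monodromy theorem \cite[Lemma~4.5]{Sch73} and to Deligne's finiteness theorem \cite{Del87}. The difficulty here is that the degree of $x$ is not bounded in advance.

The invariant Hermitian form has the same signature on both sides of the circle. This makes a certain quartic polynomial in $x$ totally positive, and Fekete's argument \cite{Fek23} then bounds the degree. Hence $x$ is twice the cosine of a rational angle. Our choice of the $\xi_j$ leaves only $x=\pm2$, and a harmonic function on the annulus around the circle excludes these two values. For Theorem~\ref{thm:group} we encode a small rational $\lambda$ in a group by means of a Belyi map.

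\medskip

Theorem~\ref{thm:line} is proved in Section~\ref{sec:line}, Theorems~\ref{thm:two} and~\ref{thm:group} in Section~\ref{sec:proj}, and the corollaries in Section~\ref{sec:cor}. Section~\ref{sec:RQ} records what the method does not prove.

\section{Proof of Theorem~\ref{thm:line}}\label{sec:line}

\subsection{The cubic surface}\label{ss:cubic}
Choose standard generators $\gamma_1,\dots,\gamma_4$ of $\pi_1(U_\lambda)$ around $0,\lambda,1,\infty$, with product $1$. If $|\lambda|<1$, choose them so that $\gamma_1\gamma_2$ is the core circle of the annulus $|\lambda|<|t|<1$. A point $\rho$ of $M_\lambda$ is the conjugacy class of matrices $A_j=\rho(\gamma_j)\in\SL_2(\C)$ with
\[A_1A_2A_3A_4=1,\qquad \tr A_j=a_j.\]
The $A_j$ are diagonalizable and $A_j^n=1$. A product $\xi_1^{\pm1}\xi_2^{\pm1}$ has order $p_1$ or $p_2$, and a product $\xi_3^{\pm1}\xi_4^{\pm1}$ has order $p_3$ or $p_4$. So the $A_j$ have no common eigenvector, and $\rho$ is irreducible.

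By the theorem of Vogt and Fricke (see \cite{Gol09}), the functions
\[x=\tr A_1A_2,\qquad y=\tr A_2A_3,\qquad z=\tr A_1A_3\]
identify $M_\lambda$ with the surface
\begin{multline}\label{eq:cubic}
x^2+y^2+z^2+xyz=(a_1a_2+a_3a_4)x+(a_1a_4+a_2a_3)y\\
+(a_1a_3+a_2a_4)z+4-a_1a_2a_3a_4-\textstyle\sum_ja_j^2,
\end{multline}
and every trace of $\rho$ is a polynomial over $\Z$ in $a_1,\dots,a_4,x,y,z$. This surface is irreducible. Indeed, a linear factor of the equation would involve only one variable, and fixing one variable leaves the squares of the other two.

An automorphism $\tau\in\Aut(\C)$ sends $\rho\in M_\lambda(\zeta)$ to a point $\tau\rho\in M_\lambda(\tau\zeta)$. We call $\rho$ {\it integral} if its traces are algebraic integers, and {\it totally real} if the traces of every $\tau\rho$ are real.

\subsection{Totally real integral points}
In this subsection $\lambda$ plays no role.

\begin{lem}\label{lem:comm}
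If $\rho$ is integral, then $A_1A_2\neq A_2A_1$ and $A_3A_4\ne A_4A_3$.
\end{lem}

\begin{proof}
Suppose that $A_1$ and $A_2$ commute. We may assume that $A_1=\diag(\xi_1,\xi_1^{-1})$ and $A_1A_2=\diag(\omega,\omega^{-1})$, where $\omega$ is $\zeta_1^2$ or $\zeta_2^2$. If $u$ is the upper left entry of $A_3$, then
\[ z=u(\xi_1-\xi_1^{-1})+a_3\xi_1^{-1},\qquad a_4=u(\omega-\omega^{-1})+a_3\omega^{-1}.\]
The order of $\xi_1^2$ is not a prime power, so $\xi_1-\xi_1^{-1}$ is a unit. By the first equation $u$ is an algebraic integer. By the second, the non-unit $1-\omega$ divides
\[a_3-a_4=(\zeta_3-\zeta_3^{-1})(\zeta_4-\zeta_4^{-1}).\]
This is impossible, as $1-\omega$ divides $p_1p_2$ and $a_3-a_4$ divides $p_3p_4$. The same argument applies to $(A_3,A_4,A_1,A_2)$.
\end{proof}

Put $s_j=\zeta_j^2+\zeta_j^{-2}$ and $P(T)=\prod_{j=1}^4(T-s_j)$. The sign computation in the next lemma is classical; compare the description of the real points of \eqref{eq:cubic} in \cite{BG99}.

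\begin{lem}\label{lem:pos}
If $\rho$ is integral and totally real, then $\tau(P(x))>0$ for all $\tau\in\Aut(\C)$.
\end{lem}

\begin{proof}
The hypothesis is stable under $\Aut(\C)$, so it suffices to show that $P(x)>0$. We have $s_1+s_2=a_1a_2$ and $s_1s_2=a_1^2+a_2^2-4$. The trace identity for a commutator gives
\[\tr[A_1,A_2]-2=a_1^2+a_2^2+x^2-a_1a_2x-4=(x-s_1)(x-s_2).\]
As $\tr A_3A_4=x$, we also have $\tr[A_3,A_4]-2=(x-s_3)(x-s_4)$.

The representation $\rho$ is irreducible and self-dual, and its character is real. So it preserves a non-degenerate Hermitian form. The eigenvectors of $A_1$ are orthogonal for this form, and we normalize them to have norm $\pm1$. In this basis, the off-diagonal entries $b,c$ of $A_2$ satisfy $c=-\bar b$ if the form is definite, and $c=\bar b$ if it is indefinite. They are non-zero by Lemma~\ref{lem:comm}. Now
\[\tr[A_1,A_2]-2=-(\xi_1-\xi_1^{-1})^2\,bc,\qquad -(\xi_1-\xi_1^{-1})^2>0.\]
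Thus $(x-s_1)(x-s_2)$ is negative in the definite case and positive in the indefinite case. The same holds for $(x-s_3)(x-s_4)$, so their product is positive.
\end{proof}

\begin{lem}\label{lem:cyc}
Let $\eta$ be a root of unity of order $m\ge3$ and let $v=\eta+\eta^{-1}$. Then $\tau(P(v))\le0$ for some $\tau\in\Aut(\C)$.
\end{lem}

\begin{proof}
We may assume that $P(v)\neq0$, and we may replace $(\eta,\zeta)$ by any conjugate.

Suppose first that $p_j\nmid m$ for some $j$. The number $4-v^2$ is a totally positive algebraic integer, so one of its conjugates is at least $1$. We may thus assume that $|v|\le\sqrt3$. We can conjugate $\zeta_j$ arbitrarily while fixing $\eta$ and the other $\zeta_i$. As $p_j\ge13$, the conjugates of $s_j$ include
\[2\cos(2\pi/p_j)>\sqrt3\qquad\text{and}\qquad -2\cos(\pi/p_j)<-\sqrt3.\]
So $P(v)$ has conjugates of both signs.

Suppose now that all the $p_j$ divide $m$. Write $m=23^km_0$ with $23\nmid m_0$. We may assume that $\eta=e^{2\pi i/m}$, and we write $\zeta_4^2=e^{2\pi ic/23}$. We look for an integer $t$ with
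\begin{equation}\label{eq:t}
\frac m{23}<t<\frac m{19},\qquad ct\equiv1\pmod{23},\qquad \gcd(t,m_0)=1.
\end{equation}
The interval has length $4m/437$, and $m\ge23m_0$. Let $w$ be the number of primes dividing $m_0$ and $\phi$ be Euler's function. By inclusion--exclusion, \eqref{eq:t} has at least $\frac4{437}\phi(m_0)-2^w$ solutions. This number is positive, because
\[\frac{\phi(m_0)}{2^w}\ \ge\prod_{q\mid m_0,\ q\text{ prime}}\frac{q-1}2\ \ge\ \frac12\cdot6\cdot8\cdot9=216>\frac{437}4.\]
Let $\tau$ raise the $m$-th roots of unity to the power $t$. Then for $j=1,2,3$,
\[\tau s_j\le2\cos\frac{2\pi}{19}<\tau v<2\cos\frac{2\pi}{23}=\tau s_4.\]
Hence $\tau(P(v))<0$.
\end{proof}

\begin{prop}\label{prop:gap}
There is $\epsilon>0$ with the following property. If $\rho$ is integral and totally real, and $|\tau x|\le2+\epsilon$ for all $\tau\in\Aut(\C)$, then $A_1A_2$ is parabolic, that is, $x=\pm2$ and $A_1A_2\ne\pm1$.
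\end{prop}

\begin{proof}
For a compact set $E\subset\R$ and $d\ge2$, put
\[\delta_d(E)=\max_{u_1,\dots,u_d\in E}\ \prod_{i\ne j}|u_i-u_j|^{1/(d(d-1))}.\]
This decreases with $d$ to the logarithmic capacity of $E$. The interval $[-2,2]$ has capacity $1$. Its equilibrium measure is unique and has full support, so every proper compact subset has capacity less than $1$. See \cite[Chapters~3 and~5]{Ran95} for these facts.

Let $K=\Q(s_1,\dots,s_4)$, a totally real field. For each embedding $\nu:K\to\R$ put
\[E_\nu(\epsilon)=\{u\in[-2-\epsilon,2+\epsilon]\ :\ P^\nu(u)\ge0\}.\]
The polynomial $P^\nu$ has four simple roots in $(-2,2)$, so $E_\nu(0)\neq[-2,2]$. Hence there is $d_0$ with $\delta_{d_0}(E_\nu(0))<1$ for all $\nu$. By compactness there is $\epsilon_1>0$ with $\delta_{d_0}(E_\nu(\epsilon_1))<1$ for all $\nu$.

Let $\rho$ satisfy the hypothesis with $\epsilon=\epsilon_1$, and let $f$ be the minimal polynomial of $x$ over $K$. By Lemma~\ref{lem:pos}, all roots of $f^\nu$ lie in $E_\nu(\epsilon_1)$. If $\deg f\ge d_0$, the discriminant of $f$ is a non-zero algebraic integer all of whose conjugates have absolute value less than $1$, which is absurd. So $x$ has bounded degree and bounded conjugates, and it belongs to a finite set independent of $\rho$.

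Choose $0<\epsilon\le\epsilon_1$ so that no conjugate of an element of this finite set has absolute value in $(2,2+\epsilon]$. Under the hypothesis for this $\epsilon$, all conjugates of $x$ lie in $[-2,2]$. By Kronecker's theorem, $x=\eta+\eta^{-1}$ for a root of unity $\eta$. Lemmas~\ref{lem:pos} and~\ref{lem:cyc} give $x=\pm2$, and Lemma~\ref{lem:comm} gives $A_1A_2\ne\pm1$.
\end{proof}

\subsection{Period maps}
Let $\HH$ be the upper half-plane, with its metric of curvature $-1$. Let $X$ be smooth, connected and quasi-projective, with universal cover $\tilde X$.

\begin{defn}
A representation $\rho:\pi_1(X)\to\SL_2(\C)$ has property {\rm(H)} if, after conjugation, either it takes values in $\SU(2)$, or it takes values in $\SL_2(\R)$ and there is a $\rho$-equivariant holomorphic map $\varphi:\tilde X\to\HH$.
\end{defn}

Property (H) can be checked on any dense Zariski open subset $X^\circ\subset X$. Indeed, an equivariant map on the universal cover of $X^\circ$ descends to the preimage of $X^\circ$ in $\tilde X$. Since $\HH$ is isomorphic to a disc, it extends to a map $\tilde X\to\HH$ by Riemann's extension theorem and the maximum principle.

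\begin{lem}\label{lem:H}
Let $\rho:\pi_1(X)\to\SL_2(\C)$ be irreducible and $\Z$-Hodge. Then its traces are algebraic integers, and $\tau\rho$ has property {\rm(H)} for every $\tau\in\Aut(\C)$.
\end{lem}

\begin{proof}
The map $\pi_1(X^\circ)\to\pi_1(X)$ is surjective, so we may shrink $X$ and assume that $\rho$ is a direct factor of a complexified polarizable variation of $\Z$-Hodge structure. Its eigenvalues are then algebraic integers, and every $\tau\rho$ is a direct factor of the same variation.

An irreducible direct factor of a polarizable variation underlies a polarized complex variation of Hodge structure \cite[Proposition~1.13]{Del87}. If the polarization of $\tau\rho$ is definite, $\tau\rho$ is unitary. Otherwise it has signature $(1,1)$, and the Hodge filtration is a holomorphic line subbundle on which the polarization has constant sign. This gives the map to $\HH$.
\end{proof}

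\begin{lem}\label{lem:annulus}
Given $\epsilon>0$, there is $\lambda_0>0$ such that the following holds for $0<|\lambda|<\lambda_0$ and every $\zeta$. If $\rho\in M_\lambda(\zeta)$ has property {\rm(H)}, then $|x|\le2+\epsilon$ and $A_1A_2$ is not parabolic.
\end{lem}

\begin{proof}
The unitary case is clear, so let $\varphi:\tilde U_\lambda\to\HH$ be equivariant. Assume that $|\lambda|<1/4$. Let $R$ be the annulus $|\lambda|<|t|<1$, and let $\tilde R\subset\tilde U_\lambda$ be the component of its preimage which is stable under $\gamma=\gamma_1\gamma_2$. The closed geodesic of $R$ has hyperbolic length $L=2\pi^2/\log(1/|\lambda|)$. By the Schwarz--Pick lemma, $\rho(\gamma)$ moves some point of $\HH$ by at most $L$. Thus $|x|\le2\cosh(L/2)$, which proves the first claim.

Suppose that $\rho(\gamma)$ is parabolic. After conjugation in $\SL_2(\R)$,
\[\rho(\gamma)=\pm\begin{pmatrix}1&\kappa\\0&1\end{pmatrix},\qquad\kappa=\pm1.\]
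On $\tilde R$, the map $\varphi$ is the sum of $\pm\frac1{2\pi i}\log t$ and a single-valued holomorphic function on $R$. So $h=\im\varphi$ is a positive harmonic function on $R$, and its mean on the circle $|t|=s$ is a constant plus $\pm\frac1{2\pi}\log s$. Therefore one of the circles $|t|=1/2$ and $|t|=2|\lambda|$ contains a point $t_0$ with
\begin{equation}\label{eq:lower}
h(t_0)\ge\frac1{2\pi}\log\frac1{4|\lambda|}.
\end{equation}

We now bound $h(t_0)$ from above, independently of $\lambda$. The involution $t\mapsto\lambda/t$ exchanges the two circles and the two pairs of punctures. So it is enough to treat the case $|t_0|=1/2$; the other case is the same with $a_2,a_1$ in place of $a_3,a_4$. Let $\delta$ be the minimum of the numbers $|a_1\pm a_2|$ and $|a_3\pm a_4|$ over all $\zeta$. It is positive, because $a_1\pm a_2=(\zeta_1\pm\zeta_1^{-1})(\zeta_2\pm\zeta_2^{-1})$, and similarly for $a_3\pm a_4$.

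The domain $D=\{t\in\C:|t|>1/4,\ t\ne1\}$ lies in $U_\lambda$ and does not depend on $\lambda$. There is a loop $\alpha$ in $D$, based at $t_0$ and encircling $1$, whose product with the circle $|t|=1/2$ is freely homotopic to a loop around $\infty$. We can choose it with hyperbolic length in $D$ at most an absolute constant $C$. Lift $t_0$ to $\tilde R$, let $w$ be its image under $\varphi$, and write $(c,d)$ for the bottom row of $\rho(\alpha)$. Then
\[a_4=\tr\rho(\gamma\alpha)=\pm(a_3+\kappa c),\]
so $|c|\ge\delta$. Applying the Schwarz--Pick lemma on $D$, we get
\[C\ \ge\ {\rm dist}(w,\rho(\alpha)w)\ \ge\ \log\frac{\im w}{\im\rho(\alpha)w}\ =\ \log|cw+d|^2\ \ge\ 2\log\big(\delta\,h(t_0)\big).\]
For small $|\lambda|$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:line} 1)}
Take $\epsilon$ from Proposition~\ref{prop:gap} and $\lambda_0$ from Lemma~\ref{lem:annulus}. We keep this $\lambda_0$ for the rest of the paper. By Lemma~\ref{lem:H}, it suffices to prove the following.

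\begin{prop}\label{prop:main}
Let $0<|\lambda|<\lambda_0$. There is no integral $\rho\in M_\lambda$ such that $\tau\rho$ has property {\rm(H)} for every $\tau\in\Aut(\C)$.
\end{prop}

\begin{proof}
Such a $\rho$ is totally real. Lemma~\ref{lem:annulus}, applied to every $\tau\rho$, gives $|\tau x|\le2+\epsilon$. By Proposition~\ref{prop:gap}, $A_1A_2$ is parabolic. This contradicts Lemma~\ref{lem:annulus}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:line} 2)}\label{ss:arith}
The reduction to mapping class groups follows \cite[Section~8]{LL24b}. Finite orbits on the surfaces \eqref{eq:cubic} are studied in \cite{CL09} and classified in \cite{LT14}, but a direct argument suffices here.

Let $\lambda$ be transcendental and $\rho\in M_\lambda$ be arithmetic. We only use the following consequence: $\rho$ comes from a continuous $\ell$-adic representation of the geometric \'etale fundamental group whose isomorphism class is fixed by $\Gal(\bar k/k)$, for some finitely generated field $k\ni\lambda$. The outer action of $\Gal(\bar k/k\bar\Q)$ factors through the \'etale fundamental group of the $\lambda$-line $\PP^1\setminus\{0,1,\infty\}$ over $\bar\Q$. Its image there is open, as $\lambda$ is transcendental. Hence $\rho$ has finite orbit under the topological fundamental group of the $\lambda$-line, which is the pure mapping class group of $U_\lambda$.

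In particular, a power of the Dehn twist along $\gamma_1\gamma_2$ fixes $\rho$. With $B=A_1A_2$, this gives an integer $e\ge1$ and a matrix $g$ such that
\[gA_jg^{-1}=B^eA_jB^{-e}\quad(j=1,2),\qquad gA_jg^{-1}=A_j\quad(j=3,4).\]
Two non-commuting $2\times2$ matrices have only scalars in their common centralizer. So if neither $(A_1,A_2)$ nor $(A_3,A_4)$ is a commuting pair, then $g$ and $B^e$ are scalar. If one of the pairs commutes, then $B=(A_3A_4)^{-1}$ is a product of commuting elements of finite order. In either case $B$ has finite order.

The same argument for the standard generating systems $(A_2,A_3,A_4,A_1)$ and $(A_1,A_3,A_3^{-1}A_2A_3,A_4)$ shows that $A_2A_3$ and $A_1A_3$ have finite order. Thus $x,y,z$ are algebraic integers with all conjugates in $[-2,2]$, and $\rho$ is integral and totally real. By Proposition~\ref{prop:gap}, $B$ is parabolic, so it has infinite order. This is a contradiction.
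\qed

\section{Proof of Theorems~\ref{thm:two} and~\ref{thm:group}}\label{sec:proj}

\subsection{Fuchsian groups}
We say that a cocompact Fuchsian group $\Delta\subset\PSL_2(\R)$, together with an isomorphism $\Delta\backslash\HH\cong\PP^1$, is {\it adapted to $\lambda$} if the ramification indices of $\HH\to\PP^1$ over $0,\lambda,1,\infty$ are divisible by $n$. Let $\Sigma$ be the branch locus and $e_b$ the index over $b\in\Sigma$. Then $\Delta$ is the quotient of $\pi_1(\PP^1\setminus\Sigma)$ by the relations $\gamma_b^{e_b}=1$, where $\gamma_b$ is a loop around $b$.

The points of $M_\lambda$ are exactly the rank two representations of $\Delta$ for which $\gamma_b$ has eigenvalues $\xi_j^{\pm1}$ at the four distinguished points, and eigenvalues $1,1$ at the others. The characteristic polynomial of an element of finite order is locally constant on $M_B(\Delta,2)$. Since $M_\lambda$ is irreducible, it is a connected component of $M_B(\Delta,2)$.

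By a {\it fibration} we mean a proper surjective holomorphic map with connected fibres.

\begin{prop}\label{prop:desc}
Let $0<|\lambda|<\lambda_0$ and let $\Delta$ be adapted to $\lambda$. Let $X$ be a smooth projective variety with $\pi_1(X)=\Delta$ which admits a $\Delta$-equivariant fibration $F:\tilde X\to\HH$. Then no point of $M_\lambda$ is $\Z$-Hodge on $X$.
\end{prop}

\begin{proof}
Let $\rho$ be such a point. By Lemma~\ref{lem:H}, it is integral and every $\tau\rho$ has property (H) on $X$. A holomorphic map $\tilde X\to\HH$ factors through $F$, because $F_*\mathcal O_{\tilde X}=\mathcal O_\HH$. So each non-unitary $\tau\rho$ admits an equivariant holomorphic map $\HH\to\HH$. Pulling it back to the universal cover of $\PP^1\setminus\Sigma$, we see that $\tau\rho$ has property (H) on $\PP^1\setminus\Sigma$, hence on $U_\lambda$. This contradicts Proposition~\ref{prop:main}.
\end{proof}

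The next two lemmas are well known. We include the proofs because we need to keep track of the fibration.

\begin{lem}\label{lem:surf}
Let a group $\Gamma$ act holomorphically on $\HH$. Assume that a normal subgroup $\Gamma_0$ of finite index acts freely, properly and cocompactly. Assume also that $\Gamma\backslash\HH=\PP^1$, with branch locus defined over an algebraically closed field $k\subset\C$. Then there is a smooth projective surface $X$ defined over $k$, with $\pi_1(X)=\Gamma$, which admits an equivariant fibration $\tilde X\to\HH$.
\end{lem}

\begin{proof}
The curve $C_0=\Gamma_0\backslash\HH$ and the action of $G=\Gamma/\Gamma_0$ on it are defined over $k$. By Serre's construction \cite[Proposition~15]{Ser58}, $G$ acts freely on a simply connected smooth projective surface $Y$ over $k$. The smooth projective threefold $(C_0\times Y)/G$ has universal cover $\HH\times Y$ and fundamental group $\Gamma$. Let $X$ be a smooth hyperplane section defined over $k$. By the Lefschetz theorem $\pi_1(X)=\Gamma$, and $\tilde X$ is a closed submanifold of $\HH\times Y$.

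The projection $\tilde X\to\HH$ is equivariant. It is the base change of a morphism $X_0=\Gamma_0\backslash\tilde X\to C_0$ which is an isomorphism on $\pi_1$, and in particular is surjective. In the Stein factorization $X_0\to C'\to C_0$, the genus of $C'$ is at most that of $C_0$, since $H_1(X_0)$ surjects onto $H_1(C')$. As $C_0$ has genus at least $2$, the Riemann--Hurwitz formula gives $C'=C_0$. So the fibres are connected.
\end{proof}

\begin{lem}\label{lem:SB}
Let $X$ be a smooth projective variety whose fundamental group is isomorphic to a cocompact Fuchsian group $\Delta$. Then there are an embedding $\iota:\Delta\to\PSL_2(\R)$ with discrete cocompact image and an $\iota$-equivariant fibration $F:\tilde X\to\HH$.
\end{lem}

\begin{proof}
Let $\Delta_0\subset\Delta$ be a torsion-free normal subgroup of finite index. It is a surface group of some genus $g\ge2$. The theorem of Siu and Beauville \cite{Siu87,Bea91} says that a compact K\"ahler manifold whose fundamental group surjects onto such a group admits a fibration onto a curve of genus at least $g$. We thus get a fibration $X_0=\Delta_0\backslash\tilde X\to C_0$. It is surjective on $\pi_1$, so $C_0$ has genus $g$. As surface groups are Hopfian, it is an isomorphism on $\pi_1$. It therefore lifts to a fibration $F:\tilde X\to\HH$.

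For $\gamma\in\Delta$, the map $F\circ\gamma$ factors through $F$. This defines a homomorphism $\iota:\Delta\to\Aut(\HH)$ for which $F$ is equivariant. It embeds $\Delta_0$ as a cocompact lattice. So its image is discrete and cocompact, and its kernel is finite. Finally, a cocompact Fuchsian group has no non-trivial finite normal subgroup.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}\label{ss:two}
Choose a rational $\lambda$ with $0<\lambda<\lambda_0$. Let $\Delta$ uniformize $\PP^1$ with four cone points of order $n$ at $0,\lambda,1,\infty$. Lemma~\ref{lem:surf}, with $k=\bar\Q$, gives a surface $X$ with $\pi_1(X)=\Delta$. The component $M=M_\lambda$ has property 1) by Section~\ref{ss:cubic}, and property 2) by Proposition~\ref{prop:desc}.
\qed

\subsection{Proof of Theorem~\ref{thm:group}}\label{ss:group}
Fix an integer $N\ge3$ with $\lambda=1/N<\lambda_0$. Consider Belyi's polynomial \cite{Bel79}
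\[\beta(t)=\frac{N^N}{(N-1)^{N-1}}\ t\,(1-t)^{N-1}.\]
It is ramified exactly at $1,\lambda,\infty$, with indices $N-1,2,N$. It maps $0,1$ to $0$, and $\lambda$ to $1$. Put $e=nN(N-1)$, and let $\Delta$ be the triangle group which uniformizes $\PP^1$ with cone points of order $e$ at $0,1,\infty$. The ramification indices of $\beta$ divide $e/n$. So $\beta$ is the orbifold covering defined by a subgroup $\Delta_1\subset\Delta$ of index $N$, and $\Delta_1$ is adapted to $\lambda$. Put
\[E=\{\pm1\}^{\Delta/\Delta_1},\qquad\Gamma=E\rtimes\Delta,\qquad r=2N,\]
where $\Delta$ permutes the coordinates of $E$.

The group $\Gamma$ acts on $\HH$ through $\Delta$. A torsion-free normal subgroup of finite index in $\Delta$ which is contained in $\Delta_1$ centralizes $E$, so it is normal in $\Gamma$. Lemma~\ref{lem:surf} now gives assertion 1).

Let $\chi$ be the character of $E\rtimes\Delta_1$ which is trivial on $\Delta_1$ and which on $E$ is the coordinate at the trivial coset. Let $M'\subset M_B(\Gamma,2N)$ be the locus where each of the $N$ coordinate characters of $E$ occurs twice. It is open and closed, since $E$ is finite. The map
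\[\rho\longmapsto{\rm Ind}_{E\rtimes\Delta_1}^\Gamma(\chi\otimes\rho)\]
is an isomorphism from $M_B(\Delta_1,2)$ onto $M'$. Its inverse takes a representation to its $\chi$-eigenspace under $E$. We define $M$ to be the image of $M_\lambda$. It is a two-dimensional connected component of $M_B(\Gamma,2N)$.

Let $X$ be smooth and projective with $\pi_1(X)\cong\Gamma$. Suppose that the point of $M$ induced from $\rho\in M_\lambda$ is $\Z$-Hodge. Its restriction to $\Delta_1$ contains $\rho$ as a direct factor. So $\rho$ is $\Z$-Hodge on the finite \'etale cover $X_1=\Delta_1\backslash\tilde X$.

Apply Lemma~\ref{lem:SB} to $\Delta\backslash\tilde X$. Isomorphisms of cocompact Fuchsian groups are induced by homeomorphisms of $\HH$ \cite{Mac67}, and a triangle orbifold has a unique hyperbolic structure. Hence $\iota$ is conjugation by an isometry $\sigma$ of $\HH$, and $\sigma^{-1}\circ F$ is equivariant for the original action of $\Delta$.

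If $\sigma$ is holomorphic, this contradicts Proposition~\ref{prop:desc} for $X_1$. If $\sigma$ is antiholomorphic, we replace $X_1$ by its complex conjugate, on whose universal cover $\sigma^{-1}\circ F$ is holomorphic. The representation $\rho$ remains $\Z$-Hodge, as one sees by exchanging $H^{p,q}$ and $H^{q,p}$. We reach the same contradiction, which proves assertion 2).
\qed

\section{Proof of Corollaries~\ref{cor:arith} and~\ref{cor:lift}}\label{sec:cor}

\subsection{Proof of Corollary~\ref{cor:arith}}
Carry out the construction of Section~\ref{ss:two} with a transcendental $\lambda$ such that $|\lambda|<\lambda_0$. No point of $M_\lambda$ is $\Z$-Hodge on $X$, by Proposition~\ref{prop:desc}.

Let $f:X\to\PP^1$ be the morphism induced by the fibration, and put $X^\circ=f^{-1}(U_\lambda)$. As $f$ has connected fibres, $X^\circ\to U_\lambda$ is surjective on geometric fundamental groups. This surjection is Galois equivariant over any field of definition of $f$. So if $\rho\in M_\lambda$ is arithmetic on $X$, it comes from an $\ell$-adic local system on $U_\lambda$ whose isomorphism class is fixed by the Galois group of a finitely generated field. Section~\ref{ss:arith} shows that this is impossible.
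\qed

\subsection{Proof of Corollary~\ref{cor:lift}}
We use the following theorem of de Jong and Esnault \cite[Theorem~1.4]{dJE24}. Suppose that a smooth quasi-projective complex variety carries an irreducible local system with trivial determinant and quasi-unipotent local monodromies. Then, after shrinking the base of a model, each geometric closed fibre carries an irreducible tame $\ell$-adic local system which descends to a finite field, for every $\ell$ different from the characteristic. Its lift has the same rank, determinant and semi-simplified local monodromies as the given local system.

Let $N$, $\lambda=1/N$ and $\beta$ be as in Section~\ref{ss:group}, and apply this theorem to a point of $M_\lambda$. For all large $p$ and all $\ell\ne p$ we obtain a local system $\mathbb V$ on $U_\lambda$ over $\bar\F_p$ whose lift lies in $M_\lambda(\zeta)$ for some $\zeta$. An irreducible local system on a curve which descends to a finite field is of geometric origin, by the proof of the Langlands correspondence, due to Drinfeld in rank two and to Lafforgue \cite{Laf02} in general. So $\mathbb V$ is of geometric origin.

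Put $T=\PP^1\setminus\{0,1,\infty\}$. For $p>N$, the map $\beta^{-1}(T)\to T$ is finite \'etale over $\Z_p$ and tame. Hence $\mathbb L=\beta_*(\mathbb V|_{\beta^{-1}(T)})$ is tame, semi-simple, of rank $2N$ and of geometric origin. Its lift is the direct image of the lift of $\mathbb V$. If the lift of $\mathbb L$ were $\Z$-Hodge, so would be its pull-back by $\beta$, which contains the lift of $\mathbb V$ as a direct factor. This contradicts Theorem~\ref{thm:line}~1).
\qed

\section{Remarks and Questions}\label{sec:RQ}

\subsection{Sharpness}
Neither the dimension of $X$ nor the rank in Theorem~\ref{thm:two} can be lowered. For a projective curve, $M_B(X,r)$ is connected and contains the trivial local system. In rank one, every component contains a character of finite order. A zero-dimensional component without a point of geometric origin would contradict Simpson's conjecture, on which our results have no bearing.

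\subsection{Integrality and Hodge structures separately}
Equation \eqref{eq:cubic} is monic in $z$ with algebraic integer coefficients, so integral points are Zariski dense in our components. By Simpson's theorem, the components also contain complex variations of Hodge structure. What they lack is an integral point all of whose conjugates are variations of Hodge structure. For examples of rational variations which are not integral, see Baldi--Lam \cite{BL26}.

\subsection{Arithmetic points over number fields}
We exclude arithmetic points only when $\lambda$ is transcendental. In particular, we do not prove the arithmetic analogue of Theorem~\ref{thm:two} or Theorem~\ref{thm:group}.

\begin{question}
Is $M_\lambda$ free of arithmetic points for algebraic $\lambda$ with $0<|\lambda|<\lambda_0$?
\end{question}

By Theorem~\ref{thm:line} 1), a negative answer would give an irreducible arithmetic local system which is not of geometric origin, contrary to the relative Fontaine--Mazur conjecture.

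\subsection{The rank in Theorem~\ref{thm:group}}
We have not computed $\lambda_0$, so the rank $r=2N$ is not explicit.

\begin{question}
Does Theorem~\ref{thm:group} hold with $r=2$? Does it hold with $\Gamma$ a triangle group?
\end{question}

\end{document}
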